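\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eu}{\mathfrak{e}}

\begin{document}

\title{Quantifying overlap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textit{2020 Mathematics Subject Classification.} 52A35, 05E45, 55M20, 20J06.}

\begin{abstract}
We prove that for every continuous map from a simplex to $\R^d$, some point lies in the images of at least a $(4\sqrt2)^{-(d+1)}$ fraction of the $d$-dimensional faces. This replaces the factorial bound in Gromov's overlap theorem and in B\'ar\'any's first selection lemma by an exponential bound, which is optimal up to the base. We derive it from a count of Tverberg partitions: for prime powers $r\to\infty$, every continuous map $\Delta_{(r-1)(d+1)}\to\R^d$ has at least $((r-1)!)^{(1-o(1))d}$ Tverberg partitions into $r$ parts. This is the exponent predicted by Sierksma's conjecture, and twice the exponent previously known.
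\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Two basic theorems describe how the faces of a simplex must overlap under a continuous map to $\R^d$. The topological Tverberg theorem states that if $r$ is a prime power and $N=(r-1)(d+1)$, then every continuous map $\Delta_N\to\R^d$ has a \emph{Tverberg partition}: a partition of the vertices into $r$ faces whose images share a point. It is due to Tverberg~\cite{tverberg} for affine maps and all $r$, to B\'ar\'any, Shlosman, and Sz\H ucs~\cite{BSS} for primes, and to \"Ozaydin~\cite{ozaydin} for prime powers. For other $r$ the continuous version fails in high dimensions~\cite{MabW,BFZ19}. Gromov's overlap theorem~\cite{gromov10} states that for every continuous map $\Delta_{n-1}\to\R^d$, some point lies in the images of at least $(c_d-o(1))\binom{n}{d+1}$ faces of dimension $d$, where $c_d>0$. Its affine case is the first selection lemma of Boros and F\"uredi~\cite{BF} and B\'ar\'any~\cite{barany}.

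Adams, Frick, Harrison, Sadovek, and Superdock~\cite{AFHSS} made the topological Tverberg theorem quantitative by measuring how discontinuous a function must be in order to violate it. Here we take up two older quantitative questions: how large is the optimal constant $c_d$, and how many Tverberg partitions must a map have?

For the first question, the known bounds are
\[
\frac{2d}{(d+1)\,(d+1)!}\ \le\ c_d\ \le\ \frac{(d+1)!}{(d+1)^{d+1}}.
\]
The lower bound is Gromov's~\cite{gromov10}. Matou\v{s}ek and Wagner~\cite{MatW} and Kr\'al', Mach, and Sereni~\cite{KMS} improved it for $d\ge3$, without changing its order $e^{-\Theta(d\log d)}$. To our knowledge no better order was known even for affine maps. The upper bound has order $e^{-\Theta(d)}$ and is due to Bukh, Matou\v{s}ek, and Nivasch~\cite{BMN}, who conjectured that it is tight for affine maps. We show that the upper bound has the correct order.

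\begin{theorem}[Exponential overlap]
\label{thm:overlap-intro}
Let $n\ge d+1$. For every continuous map $f\colon\Delta_{n-1}\to\R^d$, some point of $\R^d$ lies in the images of at least $(4\sqrt2)^{-(d+1)}\binom{n}{d+1}$ faces of dimension $d$.
\end{theorem}

Thus $c_d=e^{-\Theta(d)}$, for both continuous and affine maps. Theorem~\ref{thm:overlap-intro} follows from the slightly stronger Theorem~\ref{thm:overlap}. There is also a colorful version, for which the bounds of Karasev~\cite{karasev} and Jiang~\cite{jiang} for affine maps have order $1/(d+1)!$.

\begin{theorem}[Colorful overlap]
\label{thm:colorful-intro}
Let $V_0,\dots,V_d$ be disjoint nonempty finite sets. For every continuous map $f\colon V_0*\dots*V_d\to\R^d$, some point lies in the images of at least $67^{-(d+1)}|V_0|\cdots|V_d|$ faces of dimension $d$.
\end{theorem}

Both theorems are consequences of our answer to the second question. Let $T(r,d)$ be the least number of Tverberg partitions of a continuous map $\Delta_N\to\R^d$. Placing $r-1$ points at each vertex of a $d$-simplex and one point at its center gives $T(r,d)\le((r-1)!)^d$. Sierksma~\cite{sierksma} conjectured that no affine map has fewer partitions. For $r=p^k$ with $p$ prime, Vu\'ci\'c and \v{Z}ivaljevi\'c~\cite{VZ} ($k=1$) and Hell~\cite{hell} proved
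\begin{equation}
\label{eq:VZH}
T(r,d)\ \ge\ \frac{1}{(r-1)!}\Big(\frac{r}{k+1}\Big)^{\lceil N/2\rceil},
\end{equation}
which is roughly the square root of the conjectured value. This has remained the best general bound, also for affine maps; see~\cite{BB,soberon} for recent accounts. In the next theorem, $\ell(p)\le2\log_2p$ is the length of a shortest addition chain for $p$ (see Section~\ref{sec:background}).

\begin{theorem}[Many Tverberg partitions]
\label{thm:count-intro}
Let $d\ge1$, let $r=p^k$ be a prime power, and set
\[
N=(r-1)(d+1),\qquad \beta=\min\big\{k\ell(p)+1,\ \sqrt2\,(3\ell(p)+1)\big\}.
\]
Then
\[
T(r,d)\ \ge\ \frac{1}{(r-1)!}\Big(\frac{r}{\beta}\Big)^{N}\ \ge\ \frac{((r-1)!)^d}{(5\log_2p)^{N}}.
\]
In particular, $T(r,d)=((r-1)!)^{(1-o(1))d}$ as $r\to\infty$ through prime powers, uniformly in $d$.
\end{theorem}

For fixed $p$ this is Sierksma's bound up to a constant factor per vertex. For $p=2$ we have $\beta\le\min\{k+1,4\sqrt2\}$, so the exponent in~\eqref{eq:VZH} doubles. For some small $r$ with $p$ odd,~\eqref{eq:VZH} remains the better bound. We do not obtain the exact values conjectured in~\cite{BMN} and~\cite{sierksma}.

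The count extends to discontinuous functions. Let $\delta(f)$ be the modulus of discontinuity of $f$, and for a partition $P=\{\sigma_1,\dots,\sigma_r\}$ of the vertices let
\[
\kappa_P(f)=\inf_{z_i\in\sigma_i}\ \frac1r\Big(\sum_{i,j=1}^r\|f(z_i)-f(z_j)\|^2\Big)^{1/2}.
\]
It is proved in~\cite[Section~4]{AFHSS} that for $r$ a prime power, some partition satisfies $\delta(f)\ge\kappa_P(f)\sqrt{1+1/(d(r-1))}$. We obtain many such partitions, with a larger constant.

\begin{theorem}
\label{thm:disc-intro}
With the notation of Theorem~\ref{thm:count-intro}, for every function $f\colon\Delta_N\to\R^d$ at least $\frac1{(r-1)!}(r/\beta)^N$ partitions $P$ satisfy $\delta(f)\ge\kappa_P(f)\sqrt{(1+\frac1d)(1+\frac1{r-1})}$.
\end{theorem}

To prove these results we label the $r$ parts by the elements of $(\Z/p)^k$. We show that there is always a Tverberg partition in which the labels of consecutive vertices differ by one of only $O(\log r)$ group elements, even after each label is shifted by a prescribed amount. Averaging over the shifts shows that a random labeling is a Tverberg partition with probability at least $\beta^{-N}$. For $r=2^k$ the number $\beta$ is bounded independently of $k$. Sending the vertices of $\Delta_N$ to random vertices of $\Delta_{n-1}$ and letting $k\to\infty$ then gives the overlap theorems.

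Several ingredients come from earlier work. Averaging over subcomplexes of the deleted join is the method of~\cite{VZ,hell}; the gain here comes from much smaller subcomplexes, which we build from a resolution of Tate~\cite{tate}. For $p=2$ the unshifted labelings are those that appear in binary necklace splitting~\cite{asada,JPZ}. B\'ar\'any~\cite{barany} deduced the first selection lemma from Tverberg's theorem by a different argument that relies on convexity. A Borsuk--Ulam theorem with $2^k$ parts, followed by the limit $k\to\infty$, also underlies Gromov's waist theorem~\cite{gromov03}.

Section~\ref{sec:background} fixes notation and recalls the topological obstruction. In Section~\ref{sec:count} we count Tverberg partitions and prove Theorems~\ref{thm:count-intro} and~\ref{thm:disc-intro}. In Section~\ref{sec:overlap} we deduce Theorems~\ref{thm:overlap-intro} and~\ref{thm:colorful-intro}.

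\section{Background and preliminaries}
\label{sec:background}

\subsection*{General}

Maps are continuous, while functions need not be. The simplex $\Delta_N$ has vertices $0,\dots,N$, and we identify faces with their vertex sets. A face $\sigma$ \emph{covers} $y$ under $f$ if $y\in f(\sigma)$. The \emph{modulus of discontinuity} $\delta(f)$ is the infimum of all $\delta$ such that every point has a neighborhood whose image has diameter at most $\delta$.

Throughout, $r=p^k$ is a prime power, $N=(r-1)(d+1)$, and $G=(\Z/p)^k$ with standard generators $g_1,\dots,g_k$. Chains, homology, and cohomology have coefficients in $\F_p$. A subscript $G$ denotes coinvariants.

\subsection*{Labelings and the deleted join}

A \emph{labeling} is a vector $x=(x_0,\dots,x_N)\in G^{N+1}$. Its \emph{parts} are the sets $\sigma_g=\{v: x_v=g\}$ for $g\in G$. It is a \emph{Tverberg labeling} of $f\colon\Delta_N\to\R^d$ if all $r$ parts are nonempty and cover a common point. Each Tverberg partition arises from exactly $r!$ labelings. Adding the same element of $G$ to all labels preserves Tverberg labelings.

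The \emph{deleted join} $E=G^{*(N+1)}$ is the simplicial complex with vertices $(v,g)$ and one facet $\{(0,x_0),\dots,(N,x_N)\}$ for each labeling $x$. The group $G$ acts freely on $E$ by translating the second coordinate.

\subsection*{General position}

The following reduction is due to Sch\"oneborn and Ziegler~\cite[Section~2]{SZ}.

\begin{lemma}
\label{lem:generic}
For every map $f\colon\Delta_N\to\R^d$ there is a map $f'\colon\Delta_N\to\R^d$ such that every Tverberg partition of $f'$ is a Tverberg partition of $f$ and has all parts of size at most $d+1$.
\end{lemma}

\begin{proof}
By compactness, every Tverberg partition of a map sufficiently close to $f$ is a Tverberg partition of $f$. Choose such a map $f'$ that is piecewise linear and in general position. If $\sigma_1,\dots,\sigma_r$ is a Tverberg partition of $f'$, then general position gives $\sum_i\max\{0,d+1-|\sigma_i|\}\le d$. Since $\sum_i(d+1-|\sigma_i|)=r(d+1)-(N+1)=d$, no term of the latter sum is negative.
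\end{proof}

\subsection*{The Euler class}

Let $V$ be the representation of $G$ on the functions $G\to\R^{d+1}$ with sum zero. It has dimension $N$. Let $\eu\in H^N(G)$ be its Euler class, that is, its top Stiefel--Whitney class if $p=2$. Set
\[
n_i=(d+1)(p-1)p^{k-i}\quad(1\le i\le k),\qquad\text{so that}\qquad n_1+\dots+n_k=N.
\]
Recall that $H_n(\Z/p)$ is one-dimensional for every $n\ge0$.

\begin{lemma}
\label{lem:euler}
If $\zeta_i\in H_{n_i}(\Z/p)$ is nonzero for each $i$, then $\langle\eu,\zeta_1\times\dots\times\zeta_k\rangle\ne0$.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_k\in H^*(G)$ be the standard polynomial generators, of degree one if $p=2$ and of degree two otherwise. Decomposing $V$ into irreducible representations shows that $\eu$ is, up to sign, the product of the classes $(\alpha_1u_1+\dots+\alpha_ku_k)^{d+1}$. Here $\alpha$ ranges over the nonzero vectors in $\F_p^k$ if $p=2$, and over one vector from each pair $\pm\alpha$ of nonzero vectors if $p$ is odd.

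Exactly $(p-1)p^{k-i}$ vectors have their first nonzero entry in position $i$. Hence the power of $u_i$ in the lexicographically leading monomial of $\eu$ has cohomological degree $n_i$. So $\eu$ has a nonzero component in the K\"unneth summand $H^{n_1}(\Z/p)\otimes\dots\otimes H^{n_k}(\Z/p)$.
\end{proof}

We use the obstruction behind the topological Tverberg theorem in the following form. See~\cite{brown} for the homological algebra.

\begin{lemma}
\label{lem:obstruction}
Let $F$ be a free resolution of $\F_p$ over $\F_p[G]$, and let $\zeta\in(F_N)_G$ be a cycle with $\langle\eu,\zeta\rangle\ne0$. Let $\varphi\colon F_{\le N}\to C_*(E)$ be an equivariant chain map that preserves augmentations. Then for every map $f\colon\Delta_N\to\R^d$, the support of $\varphi(\zeta)\in C_N(E)_G$ contains the orbit of a Tverberg labeling of $f$.
\end{lemma}

\begin{proof}
Write a point of $E$ as a formal sum $\sum_{g\in G}\lambda_gz_g$, where the $z_g\in\Delta_N$ lie in pairwise disjoint faces and the $\lambda_g\ge0$ sum to one. Send it to the function $g\mapsto(\lambda_g,\lambda_gf(z_g))$, and subtract the mean of this function. This defines an equivariant map $E\to V$. It vanishes only where all $\lambda_g$ equal $1/r$ and all $f(z_g)$ agree. It therefore has no zero on the union $Y\subseteq E$ of the facets that are not Tverberg labelings. Consequently $\eu$ pulls back to zero under the classifying map $Y/G\to BG$.

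On homology, the classifying map $E/G\to BG$ is induced by any equivariant chain map $\psi\colon C_*(E)\to F$ that preserves augmentations. Since $F_{\le N}$ is free and $F$ is a resolution, $\psi\varphi$ is equivariantly chain homotopic to the inclusion $F_{\le N}\to F$. Thus $\eu$ takes the nonzero value $\langle\eu,\zeta\rangle$ on the cycle $\varphi(\zeta)$, and this cycle cannot be supported in $Y/G$.
\end{proof}

\subsection*{Addition chains}

An \emph{addition chain} of length $\ell$ for $p$ is a sequence $1=q_0<q_1<\dots<q_\ell=p$ in which every term $q_i$ with $i\ge1$ equals $q_{i'}+q_{i''}$ for some $i',i''<i$. We write $\ell(p)$ for the least possible length. Binary expansion gives $\ell(p)\le2\log_2p$, and $\ell(2)=1$. From now on we fix a chain of length $\ell=\ell(p)$.

\section{Counting Tverberg partitions}
\label{sec:count}

The main result of this section is the following form of Theorem~\ref{thm:count-intro}, with $\beta$ as defined there.

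\begin{theorem}
\label{thm:count}
Every map $f\colon\Delta_N\to\R^d$ has at least $r^{N+1}\beta^{-N}$ Tverberg labelings in which all parts have size at most $d+1$.
\end{theorem}

\subsection{Sparse resolutions}

The differentials of the usual periodic resolution for $\Z/p$ involve all $p$ group elements. We need a resolution that involves only $\ell+1$ of them, and we obtain it from Tate's construction~\cite{tate}. For $p=2$, which is the only case used in Section~\ref{sec:overlap}, the usual resolution already suffices.

\begin{proposition}
\label{prop:resolution}
Let $R=\F_p[\Z/p]=\F_p[t]/(t^p-1)$. There is a based free resolution $Q$ of $\F_p$ over $R$, with $Q_0=R$, in which every matrix entry of every differential $Q_{j}\to Q_{j-1}$, $j\ge1$, is an $\F_p$-linear combination of $1,t^{q_0},\dots,t^{q_{\ell-1}}$.
\end{proposition}

\begin{proof}
Let $Q$ be the graded-commutative $R$-algebra with exterior generators $\xi_0,\dots,\xi_{\ell-1}$ in degree one and divided power generators $\eta_1,\dots,\eta_\ell$ in degree two. Put $\xi_\ell=0$ and define
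\[
\partial\xi_i=t^{q_i}-1,\qquad\partial\eta_i=\xi_{i'}+t^{q_{i'}}\xi_{i''}-\xi_i.
\]
The first formula is also valid for $i=\ell$, because $t^p=1$. The equation $q_i=q_{i'}+q_{i''}$ gives $\partial^2\eta_i=0$. Extend $\partial$ by the Leibniz rule and by $\partial\eta_i^{(m)}=(\partial\eta_i)\,\eta_i^{(m-1)}$. In the basis of monomials, the matrix entries of $\partial$ have the required form.

To prove exactness we change generators. Write $[q]=1+t+\dots+t^{q-1}$, and set $\bar\xi_i=\xi_i-[q_i]\,\xi_0$ for $0\le i\le\ell$. Then $\partial\bar\xi_i=0$ for all $i$, while $\bar\xi_0=0$ and $\bar\xi_\ell=-[p]\,\xi_0$. Since $[q_i]=[q_{i'}]+t^{q_{i'}}[q_{i''}]$, we have
\[
\partial\eta_i=\bar\xi_{i'}+t^{q_{i'}}\bar\xi_{i''}-\bar\xi_i.
\]
Define $\bar\eta_0=0$ and, recursively, $\bar\eta_i=\bar\eta_{i'}+t^{q_{i'}}\bar\eta_{i''}-\eta_i$. By induction, $\partial\bar\eta_i=\bar\xi_i$.

The elements $\xi_0,\bar\xi_1,\dots,\bar\xi_{\ell-1}$ and $\bar\eta_1,\dots,\bar\eta_\ell$ are obtained from the original generators by invertible triangular substitutions. Hence, as a complex,
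\[
Q\ \cong\ R\langle\xi_0,\bar\eta_\ell\rangle\otimes_R R\langle\bar\xi_1,\bar\eta_1\rangle\otimes_R\dots\otimes_R R\langle\bar\xi_{\ell-1},\bar\eta_{\ell-1}\rangle,
\]
where each factor has one exterior and one divided power generator. The first factor has rank one in each degree, and its differentials alternate between $t-1$ and $-[p]$. It is therefore the periodic resolution of $\F_p$. In every other factor, $\partial\bar\eta_i^{(m)}=\bar\xi_i\bar\eta_i^{(m-1)}$ for $m\ge1$, so that factor is chain homotopy equivalent to $R$. Thus $Q$ is a resolution of $\F_p$.
\end{proof}

\subsection{Tverberg labelings with few transitions}

Define subsets of $G$ by
\[
D_i=\{q_0g_i,\dots,q_{\ell-1}g_i\},\qquad D=\{0\}\cup D_1\cup\dots\cup D_k.
\]

\begin{definition}
A word $s=(s_1,\dots,s_N)\in D^N$ is \emph{admissible} if for each $i$ at most $n_i$ of its letters lie in $D_i$. For $a\in G^{N+1}$ and $s\in D^N$, let $x(a,s)$ be the labeling
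\[
x(a,s)_j=a_j+s_{j+1}+\dots+s_N\qquad(0\le j\le N).
\]
\end{definition}

\begin{theorem}
\label{thm:transitions}
For every map $f\colon\Delta_N\to\R^d$ and every $a\in G^{N+1}$, there is an admissible word $s$ such that $x(a,s)$ is a Tverberg labeling of $f$.
\end{theorem}

\begin{proof}
Let $F$ be the tensor product over $\F_p$ of $k$ copies of the resolution $Q$ from Proposition~\ref{prop:resolution}. It is a free resolution of $\F_p$ over $\F_p[G]$, with a basis consisting of tensor products of basis elements of $Q$. Each basis element $b$ has a multidegree $(m_1,\dots,m_k)$. If $b$ has positive degree, then $\partial b$ is an $\F_p$-linear combination of translates $h\cdot b'$ of basis elements with the following property:
\begin{equation}
\label{eq:sparse}
\text{for some $i$, passing from $b$ to $b'$ lowers only $m_i$, by one, and $h\in\{0\}\cup D_i$.}
\end{equation}

We augment both $F$ and $C_*(E)$ by $\F_p$ in degree $-1$, and define $\varphi\colon F_{\le N}\to C_*(E)$ by induction on the degree. In degree $-1$ it is the identity. For a basis element $b$ of degree $j\ge0$, let
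\[
\varphi(b)=(j,a_j)*\varphi(\partial b)
\]
be the cone over $\varphi(\partial b)$ with apex $(j,a_j)$, and extend $\F_p[G]$-linearly. Inductively, $\varphi(\partial b)$ is a cycle that uses only vertices $(v,g)$ with $v<j$. So the cone is a chain in $E$, and its boundary is $\varphi(\partial b)$. Thus $\varphi$ is an equivariant chain map that preserves augmentations.

Let $b$ have degree $j$ and multidegree $(m_1,\dots,m_k)$, and let $g\in G$. We claim that every simplex in the support of $\varphi(g\cdot b)$ has the vertices
\[
(v,\ g+a_v+s_{v+1}+\dots+s_j),\qquad 0\le v\le j,
\]
for some $s_1,\dots,s_j\in D$ of which at most $m_i$ lie in $D_i$, for each $i$. This is clear for $j=0$. For $j>0$, such a simplex is the cone with apex $(j,g+a_j)$ over a simplex in the support of $\varphi((g+h)\cdot b')$, where $h$ and $b'$ are as in~\eqref{eq:sparse}. The claim follows by induction, with $s_j=h$.

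Choose cycles $\zeta_i\in(Q_{n_i})_{\Z/p}$ that represent nonzero homology classes, and put $\zeta=\zeta_1\otimes\dots\otimes\zeta_k\in(F_N)_G$. This cycle is a combination of basis elements of multidegree $(n_1,\dots,n_k)$. By the claim, $\varphi(\zeta)$ is supported on orbits of labelings $x(a,s)$ with $s$ admissible. By Lemmas~\ref{lem:euler} and~\ref{lem:obstruction}, one of these is a Tverberg labeling.
\end{proof}

\begin{remark}
For $p=2$ we have $D=\{0,g_1,\dots,g_k\}$, and $\zeta$ is the fundamental class of $\R\mathrm P^{n_1}\times\dots\times\R\mathrm P^{n_k}$. For $a=0$, the theorem gives a Tverberg partition whose labels, read along the vertices of $\Delta_N$, form a walk on the $k$-cube that is allowed to pause. The walk changes coordinate $i$ at most $n_i$ times.
\end{remark}

The numbers $n_i$ decrease geometrically. This is what keeps the number of admissible words from growing like $k^N$.

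\begin{lemma}
\label{lem:words}
There are at most $\beta^N$ admissible words.
\end{lemma}

\begin{proof}
The bound $(k\ell+1)^N$ holds because $|D|=k\ell+1$. For the other bound, give the letter $0$ weight one and each letter of $D_i$ weight $2^{-\max\{0,i-2\}}$. The weight of a word is the product of the weights of its letters. The letters have total weight at most $1+\ell(1+1+\frac12+\frac14+\cdots)=3\ell+1$, so all words together have weight at most $(3\ell+1)^N$.

For $1\le j\le k$ we have $\sum_{i\ge j}n_i=(d+1)(p^{k-j+1}-1)\le p^{1-j}N$. Hence
\[
\sum_{i\ge3}(i-2)\,n_i=\sum_{j\ge3}\sum_{i\ge j}n_i\le N\sum_{j\ge3}2^{1-j}=\frac N2.
\]
Every admissible word therefore has weight at least $2^{-N/2}$, and there are at most $(\sqrt2\,(3\ell+1))^N$ of them.
\end{proof}

We can now carry out the count.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Lemma~\ref{lem:generic}, it suffices to show that every map has at least $r^{N+1}\beta^{-N}$ Tverberg labelings. Let $X$ be the number of Tverberg labelings, and count the pairs $(a,s)$ for which $s$ is admissible and $x(a,s)$ is a Tverberg labeling. By Theorem~\ref{thm:transitions} there are at least $r^{N+1}$ such pairs. For fixed $s$, the function $a\mapsto x(a,s)$ is a bijection of $G^{N+1}$, so each admissible $s$ occurs in exactly $X$ pairs. Lemma~\ref{lem:words} gives $\beta^NX\ge r^{N+1}$.
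\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count-intro}]
Dividing the bound in Theorem~\ref{thm:count} by $r!$ gives the first inequality. For the second, note that $\beta\le\sqrt2\,(6\log_2p+1)\le10\log_2p$. Also $r^{r-1}\ge2^{r-1}(r-1)!$ by the inequality of arithmetic and geometric means, so $r^N\ge2^N((r-1)!)^{d+1}$. Finally,
\[
d\log(r-1)!-2d(r-1)\log(5\log_2r)\ \le\ \log T(r,d)\ \le\ d\log(r-1)!,
\]
and $\log(r-1)!\sim r\log r$. This gives the asymptotic statement.
\end{proof}

\subsection{Discontinuous functions}

The passage to arbitrary functions uses piecewise linear interpolation.

\begin{proof}[Proof of Theorem~\ref{thm:disc-intro}]
We may assume that $\delta(f)$ is finite. Fix $\theta>\delta(f)$. By the Lebesgue number lemma, $\Delta_N$ has a subdivision in which every simplex has an image of diameter at most $\theta$. Let $f'$ be the map that is affine on each of these simplices and agrees with $f$ at their vertices.

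Let $P=\{\sigma_1,\dots,\sigma_r\}$ be a Tverberg partition of $f'$ with common point $y$. By Carath\'eodory's theorem, for each $i$ we can write $y=\sum_{j=0}^d\lambda_jf(z_j)$ as a convex combination, where all $z_j\in\sigma_i$ are vertices of one simplex of the subdivision. Let $Z_i$ be the random point that equals $z_j$ with probability $\lambda_j$. Then $f(Z_i)$ has mean $y$, and
\[
\mathbb E\,\|f(Z_i)-y\|^2=\frac12\sum_{j\ne j'}\lambda_j\lambda_{j'}\|f(z_j)-f(z_{j'})\|^2\le\frac{\theta^2}{2}\Big(1-\sum_j\lambda_j^2\Big)\le\frac{d\,\theta^2}{2(d+1)}.
\]
Choosing $Z_1,\dots,Z_r$ independently, we get $\mathbb E\,\|f(Z_i)-f(Z_{i'})\|^2\le\frac{d}{d+1}\theta^2$ for $i\ne i'$. Therefore
\[
\kappa_P(f)^2\le\frac{r-1}{r}\cdot\frac{d}{d+1}\,\theta^2.
\]
By Theorem~\ref{thm:count-intro}, this holds for at least $\frac1{(r-1)!}(r/\beta)^N$ partitions. There are only finitely many partitions, so letting $\theta$ decrease to $\delta(f)$ completes the proof.
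\end{proof}

\section{Heavily covered points}
\label{sec:overlap}

In this section $r=2^k$, so that $\beta\le4\sqrt2$, and we will let $k$ tend to infinity. The link between the two problems is the following. If each point is covered by only a small fraction of the faces, then a map built from randomly chosen vertices has few Tverberg labelings, while Theorem~\ref{thm:count} says that it has many.

\subsection{Overlap for the simplex}

We prove a version of Theorem~\ref{thm:overlap-intro} for arbitrary weights on the vertices.

\begin{theorem}
\label{thm:overlap}
Let $f\colon\Delta_{n-1}\to\R^d$ be a map, and let $\mu$ be a probability measure on the vertices of $\Delta_{n-1}$. Then there is a point $y\in\R^d$ such that the face spanned by $d+1$ independent $\mu$-random vertices covers $y$ with probability at least
\[
\frac{(d+1)!}{(d+1)^{d+1}}\Big(\frac{e}{4\sqrt2}\Big)^{d+1}.
\]
\end{theorem}

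\begin{proof}
Write $m=d+1$. There are only finitely many possibilities for the family of faces that cover a point. Fix a finite set $\mathcal Y\subset\R^d$ containing one point for each family that occurs. Let $\rho$ be the maximum, over $y\in\mathcal Y$, of the probability in the statement. Neither $\mathcal Y$ nor $\rho$ depends on $r$. Since covering passes to larger faces, a face spanned by at most $m$ independent random vertices covers any given point with probability at most $\rho$.

Send the vertices of $\Delta_N$ to independent $\mu$-random vertices of $\Delta_{n-1}$, and extend affinely to a map $\pi\colon\Delta_N\to\Delta_{n-1}$. Call a labeling \emph{small} if all its parts have size at most $m$. By Theorem~\ref{thm:count}, for every outcome $\pi$ the map $f\circ\pi$ has at least $r^{N+1}(4\sqrt2)^{-N}$ small Tverberg labelings.

We now bound the expected number of these from above. Fix a small labeling with parts $\sigma_g$. If it is a Tverberg labeling of $f\circ\pi$, then the $r$ faces $\pi(\sigma_g)$ all cover some point of $\mathcal Y$ under $f$. These faces are independent, because the parts are disjoint. So this event has probability at most $|\mathcal Y|\rho^r$. Every small labeling extends to a labeling of $rm$ items in which all parts have size exactly $m$. Hence there are at most $(rm)!/(m!)^r$ small labelings, and
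\[
r^{N+1}(4\sqrt2)^{-N}\ \le\ |\mathcal Y|\,\rho^r\,\frac{(rm)!}{(m!)^r}.
\]
Take $r$th roots, divide by $r^m$, and let $r=2^k\to\infty$. Since $N=(r-1)m$, the left side tends to $(4\sqrt2)^{-m}$. By Stirling's formula, the right side tends to $\rho\,(m/e)^m/m!$. This is the claimed bound on $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:overlap-intro}]
Apply Theorem~\ref{thm:overlap} to the uniform measure. Since $m!\ge(m/e)^m$, the resulting point $y$ is covered with probability at least $(4\sqrt2)^{-(d+1)}$. If some of the random vertices coincide, complete them uniformly at random to a set of $d+1$ distinct vertices. By symmetry this produces a uniformly random $d$-face, and it covers $y$ whenever the original face does.
\end{proof}

\begin{remark}
The same proof relates the two exact conjectures. If $T(r,d)=((r-1)!)^d$ for a given $d$ and infinitely many $r$, then the left side above may be replaced by $r!\,((r-1)!)^d$. In the limit this gives $c_d=(d+1)!/(d+1)^{d+1}$, the value conjectured in~\cite{BMN}.
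\end{remark}

\subsection{Colorful overlap}

To force the covering faces to be colorful, we add $d+1$ coordinates and use the constraint method of Gromov~\cite{gromov10} and Blagojevi\'c, Frick, and Ziegler~\cite{BFZ14}. Theorem~\ref{thm:colorful-intro} is the case of uniform measures in the following statement.

\begin{theorem}
\label{thm:colorful}
Let $f\colon V_0*\dots*V_d\to\R^d$ be a map, and let $\mu_i$ be a probability measure on the finite set $V_i$ for each $i$. Then there is a point $y\in\R^d$ such that the face spanned by independent random vertices $v_i\sim\mu_i$, $0\le i\le d$, covers $y$ with probability at least $(32\cdot3^{2/3})^{-(d+1)}>67^{-(d+1)}$.
\end{theorem}

\begin{proof}
As before, fix a finite set $\mathcal Y\subset\R^d$ representing all families of covering faces, and let $\rho$ be the maximum of the probability in the statement. We will apply Theorem~\ref{thm:count} in dimension $2d+1$, so put $M=(r-1)(2d+2)$.

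Since $M+1\le(2r-1)(d+1)$, we can divide the vertices of $\Delta_M$ into color classes $C_0,\dots,C_d$ of size at most $2r-1$. Let $L_i\subseteq\Delta_M$ be the subcomplex of faces with at most one vertex in $C_i$. Call the faces of $L=L_0\cap\dots\cap L_d$ \emph{rainbow}. Send each vertex of $C_i$ to an independent $\mu_i$-random vertex of $V_i$. This defines a random simplicial map $\pi\colon L\to V_0*\dots*V_d$. Extend $f\circ\pi$ to a map $f'\colon\Delta_M\to\R^d$, and define
\[
\Phi\colon\Delta_M\to\R^{2d+1},\qquad\Phi(z)=\big(f'(z),\operatorname{dist}(z,L_0),\dots,\operatorname{dist}(z,L_d)\big).
\]

Consider a Tverberg labeling of $\Phi$, with points $z_g\in\sigma_g$ that have a common image. For each $i$, some part contains at most one vertex of $C_i$, because $|C_i|<2r$. So the common value of $\operatorname{dist}(z_g,L_i)$ is zero, and all $z_g$ lie in $L$. The labeling therefore has the following property:
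\begin{itemize}
\item[$(*)$] for some $y\in\mathcal Y$, every part $\sigma_g$ contains a rainbow face $\tau$ with $y\in f(\pi(\tau))$.
\end{itemize}
By Theorem~\ref{thm:count}, for every outcome $\pi$, at least a $(4\sqrt2)^{-M}$ fraction of all labelings satisfy $(*)$.

Now fix a labeling. In $(*)$ we may take $\tau$ to be maximal among the rainbow faces in $\sigma_g$. Since $j\le3^{j/3}$ for every positive integer $j$, the number of these maximal faces is at most
\[
\prod_{i=0}^d\max\{1,|\sigma_g\cap C_i|\}\le3^{|\sigma_g|/3}.
\]
The image under $\pi$ of each of them covers a given point with probability at most $\rho$. Different parts are independent, so $(*)$ holds with probability at most $|\mathcal Y|\,3^{(M+1)/3}\rho^r$. Averaging over all labelings, we obtain
\[
(4\sqrt2)^{-M}\le|\mathcal Y|\,3^{(M+1)/3}\rho^r.
\]
Taking $r$th roots and letting $r=2^k\to\infty$ gives $\rho\ge(4\sqrt2\cdot3^{1/3})^{-(2d+2)}=(32\cdot3^{2/3})^{-(d+1)}$.
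\end{proof}

\end{document}
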